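# Learning deep ReLU networks is fixed-parameter tractable in the size alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn any Λ-Lipschitz bias-free ReLU network with S units, of any depth, from Gaussian examples in time f(S)·Õ(d²)·(Λ/ε)^{O(1)}. Previous algorithms for this class were exponential in 1/ε. Even for one hidden layer with arbitrary signs, the best bound polynomial in 1/ε was (dS/ε)^{O(S)}. For networks with biases and finite-variance label noise we obtain time Õ(d²)(Λ/ε)^{C(S)}, and we show that statistical query algorithms need an exponent that grows with S. Both algorithms apply the second-order Stein identity to nonlinear functions of the label and of the coordinates already learned.

## 1. Introduction

Let x ∼ N(0, I_d), and let F be an unknown Λ-Lipschitz ReLU network with S hidden units. From labelled examples we want a function h with ‖h−F‖ := (E(h−F)²)^{1/2} ≤ ε. We assume nothing about the signs, separation or conditioning of the weights. Some dependence on Λ is necessary [CKM].

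### Best previous results

| Class | Guarantee |
|---|---|
| No biases, any depth | Time Õ(d²)·exp(poly(S, Λ/ε)), times a factor depending on the weight norms. That factor can be traded for doubly exponential dependence on S [CKM]. |
| Same, with first layer of rank k | Time poly(d)·exp(poly(kΛ/ε)) [DIKR]. |
| No biases, one hidden layer, output weights of ℓ₁-norm at most 1 | Time (dS/ε)^{O(S)} [DK], improving [CDGKM]. |
| Same, with positive output weights | Time poly(d, S, 1/ε) [DDWZ, Zh]. |
| Biases, one hidden layer | Polynomial time under non-degeneracy assumptions [ATV]. |
| Biases, any depth | Recovery of the relevant subspace from C(F)d/ε² examples, with C(F) an unspecified constant depending on the target [DLB]. |

The exponential dependence on 1/ε in [CKM], even at constant size, is pointed out in [CDGKM] and [DK]. Those papers avoid it for one hidden layer by using correlational statistical queries, which require d^{Ω(S)} time [DKKZ]. To my knowledge, no bound of the form f(S)·poly(d, 1/ε) was known, even for one hidden layer with arbitrary signs.

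### New results

Let M ≥ 2. A continuous function F has **complexity at most M** if:

- F(x) = F(P_U x) for a subspace U with dim U ≤ M;
- U is covered by at most M convex polyhedra with nonempty disjoint interiors, each defined by at most M inequalities;
- F is affine on each polyhedron.

Extend the polyhedra to cylinders C_i ⊂ ℝ^d and write F(x) = ⟨a_i,x⟩ + b_i on C_i, with a_i ∈ U. Call F **conical** if every C_i is a cone with apex 0 and every b_i = 0.

Splitting by activation patterns shows that a network with S hidden units has complexity at most 2^S. It is conical if it has no biases. Running times count real arithmetic operations, elementary functions and Gaussian random numbers.

**Theorem 1.** There are an absolute constant c and an algorithm with the following guarantee. Given M, Λ, ε ≤ Λ/2, and examples (x, F(x)) of a Λ-Lipschitz conical F of complexity at most M, it outputs h with ‖h−F‖ ≤ ε with probability at least 0.9. It uses dK examples and Õ(d²)K time, where

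$$K=\exp(M^c)\,(\Lambda/\varepsilon)^c .$$

In particular, bias-free networks of any depth are learnable in time $2^{2^{O(S)}}\tilde O(d^2)(\Lambda/\varepsilon)^{O(1)}$.

**Theorem 2.** For every M there are a constant C(M) and an algorithm with the same guarantee, with K = (Λ/ε)^{C(M)}, for all Λ-Lipschitz F of complexity at most M with |F(0)| ≤ Λ. The labels may be y = F(x)+ξ, where the noise ξ is independent of x, Eξ = 0 and Eξ² ≤ Λ². The law of ξ need not be known.

A statistical query (SQ) of tolerance τ returns E q(x,y) to within ±τ, for a chosen function q with values in [−1,1].

**Theorem 3.** For every N there are S and c > 0 such that the following holds for d ≥ 1/c and ε ≤ c. Suppose an SQ algorithm learns 1-Lipschitz one-hidden-layer networks with S units, with biases and without noise, to error ε with probability 2/3. If it makes Q queries of tolerance τ, then Q/τ ≥ c·min(d, 1/ε)^N.

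**Limitations.** The learners are improper, whereas that of [CKM] is proper. The exponent in Theorem 1 is large, and I do not estimate C(M). For large networks and constant ε, the earlier bounds can be better. The algorithm of Theorem 1 is not an SQ algorithm as written, so Theorem 3 is evidence that biases make the problem harder, not a formal separation.

### Method

Na and Kolar [NK] recover index directions that the regression mean does not reveal. They multiply a nonlinear function of the residual, namely its square, by the second-order Stein score. The resulting matrix has its range in the unknown index space, whatever the link function is. This idea drives both algorithms here. Related uses of the identity appear in [Li] and [CKM], and growing a subspace by conditioning on it follows [CKM, DIKR, DLB].

The difficulty is to find a function whose Stein matrix is not exponentially small. In [CKM, DIKR] this function selects very large residuals, which are exponentially rare. The main new ingredients are Lemma 6 and Proposition 8, which give polynomially large signals.

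Throughout we rescale so that Λ = 1, and φ denotes the standard normal density.

## 2. From a Stein signal to a subspace

For a subspace V ⊂ ℝ^d, put

$$D=\dim V,\quad v=P_Vx,\quad \Pi=I-P_V,\quad Z=\Pi U,\quad m=\dim Z\le M,\quad z=P_Zx .$$

Then v and z are independent, and F(x) = F(v+z). Define err(V) = E Var(F(x) | v), which does not increase when V grows. With p_i = P(x∈C_i) and σ_i = |Πa_i| ≤ 1, the Gaussian Poincaré inequality gives

$$\operatorname{err}(V)\le\sum_i p_i\sigma_i^2. \tag{1}$$

A **τ-filter** is a random variable ψ = ψ(v, F(x), ξ) ∈ [−1,1] that can be computed from an example, where ξ is randomness independent of x. We require that ψ̄(v,t) = E_ξ ψ(v,t,ξ) be C¹ in t, with |∂_tψ̄| ≤ 1/τ. Its **signal** is E[ψ·(m−|z|²)].

**Proposition 4.** Let η, λ, τ ∈ (0,1]. Suppose a procedure takes any V ∋ e₁ with dim V ≤ 6M and returns at most L τ-filters. Suppose also that, whenever err(V) > η², with probability at least 1−1/(1000M) one of them has signal at least λ in absolute value.

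Then with probability at least 0.98 we can find V with dim V ≤ 6M and err(V) ≤ η². This takes 5M calls to the procedure, dK′ further examples and filter evaluations, and Õ(d²)K′ further time, where K′ = poly(M, L, 1/λ, 1/τ).

*Proof.* Start with V = ℝe₁ and put β = λτ/(4M) ≤ 1/8. Perform 5M rounds as follows.

Call the procedure. For each filter, form the empirical version Ĥ of

$$H=E[\psi\,(\Pi xx^{\mathsf T}\Pi-\Pi)].$$

Bernstein's inequality and a net of the sphere show that dK′ fresh examples give ‖Ĥ−H‖ ≤ βλ/(4M) for all filters. Use the power method to look for a filter and a unit vector g ∈ V^⊥ with |Ĥg| ≥ λ/(4M). If one is found, add u = Ĥg/|Ĥg| to V. A product with Ĥ costs O(d) per example, which gives the time bound. All failure probabilities together can be made at most 0.02.

Suppose err(V) > η². The signal equals −tr(P_Z H), so some filter has ‖H‖ ≥ λ/M, and the search succeeds. Stein's identity on V^⊥, for fixed v, gives

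$$Hg=\Pi\,E\big[\partial_t\bar\psi(v,F(x))\,\langle g,x\rangle\,\nabla F(x)\big].$$

The expectation on the right lies in U and has norm at most 1/τ. Dividing it by |Ĥg| gives a vector c ∈ U with

$$|c|\le 1/\beta,\qquad |\Pi c-u|\le\beta .$$

Consider the quadratic form q_V(a) = |Πa|² + β⁴|a|² on U. For V′ = V+ℝu we have

$$q_{V'}\le q_V,\qquad q_V(c)\ge(1-\beta)^2,\qquad q_{V'}(c)\le2\beta^2 .$$

So all eigenvalues of q_{V′} relative to q_V are at most 1, and one is at most 2β²/(1−β)² ≤ β. Hence det q_{V′} ≤ β det q_V.

With k = dim U, the determinant always lies in [β^{4k}, 2^k]. It therefore cannot shrink by the factor β in each of 5M rounds. So err(V) ≤ η² at some round, and at all later ones. ∎

## 3. Bias-free networks: proof of Theorem 1

### 3.1 Covers from random samples

Call a family of sets {R_θ : θ∈ℝ^q} **(q,r)-linear** if the statement w ∈ R_θ is a fixed Boolean combination of r inequalities that are affine in θ, with coefficients computed from w.

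Any N points define Nr hyperplanes in ℝ^q, whose arrangement has at most (2Nr+1)^q faces. So the family has VC dimension O(q log(2qr)). The ε-net theorem [HW] says that, for a family of VC dimension ν₀, a random sample of size O(ν₀α⁻¹ log(1/α)) meets every member of measure greater than α, with probability at least 0.99.

**Lemma 5.** Let α ≤ 1/2. Given samples from a distribution ν and a (q,r)-linear family, we can compute in time (qr/α)^{poly(q)} a list of members with the following property. With probability at least 0.99, every member differs from a listed one on a set of ν-measure at most α.

*Proof.* Symmetric differences form a (2q,2r)-linear family. Draw an α-net for them, and list one θ from each face of the resulting arrangement. The faces can be enumerated by inserting the hyperplanes one at a time and using linear programming. Two parameters in the same face define sets that agree on the net. ∎

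Taking the union of independent lists reduces the failure probability exponentially.

### 3.2 Every cone carries a signal

Let F be conical, and fix V with 1 ≤ D ≤ 6M and τ > 0. The algorithm draws its own noise ξ ∼ N(0,1). Put

$$X=(v,z,\xi),\qquad W=(v,\,F(x)+\tau\xi),\qquad \mathcal S=m+1-|z|^2-\xi^2 .$$

Here X is standard Gaussian in dimension n = D+m+1 ≤ 8M. The law μ of W is absolutely continuous on V×ℝ.

In this section a cone is any Borel set invariant under positive scaling. Since W is a positively homogeneous function of X,

$$\text{for every cone }B,\text{ the event }\{W\in B\}\text{ depends only on }X/|X|. \tag{2}$$

In particular, that event is independent of |X|.

**Lemma 6.** There is κ = exp(−poly(M)), independent of F, V and τ, such that for every cone B ⊂ V×ℝ some simplex Δ satisfies

$$E[\mathcal S;\ W\in\Delta\cap B]\ge\kappa\,\mu(B).$$

The reason is that conditioning on W removes one degree of freedom from (z,ξ). Near the origin this lowers the second moment. Homogeneity lets us pass to a scale at which each piece is either near the origin or negligible.

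*Proof.* Regard C_i as the cone {X : v+z ∈ C_i}, and let ι be the almost surely unique index with X ∈ C_ι. On C_i we have W = L_iX for a surjective linear map L_i. Define

$$\delta_i(w)=\min\{|X|_\infty: X\in C_i,\ L_iX=w\},$$

with min ∅ = ∞. This function is positively homogeneous. Let r₋ = 1/(2n) and r₊ = c₀M², where c₀ is a large absolute constant, and put

$$A=\{w:\ \min_i\delta_i(w)\le r_-,\ \text{ and no }\delta_i(w)\text{ lies in }(r_-,r_+]\}.$$

Split the event {W∈A∩B} into a *near part*, where δ_ι(W) ≤ r₋, and a *far part*, where δ_ι(W) > r₊. Both parts are determined by (ι,W).

*Step 1: on the near part, E[𝒮 | ι,W] ≥ 1/2.* Given (ι,W), the vector u = (z,ξ) has density proportional to e^{−|u|²/2} on a convex set Q of dimension m. On the near part, Q contains a point u₀ with |u₀| ≤ √n·r₋ = 1/(2√n).

By convexity, the sets u₀+t(Q−u₀) increase with t. Hence

$$t\mapsto t^m\int_Q e^{-|u_0+t(u-u_0)|^2/2}\,du$$

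is nondecreasing. Differentiating at t = 1 gives E⟨u,u−u₀⟩ ≤ m under the conditional law. So the conditional second moment a = E|u|² satisfies

$$a-\frac{\sqrt a}{2\sqrt n}\le m .$$

The left side is increasing for a ≥ 1/2, and it exceeds m at a = m+1/2. Thus a ≤ m+1/2.

*Step 2: the near part has probability at least κ₀μ(B).* Put r₀ = (r₋/e)(r₋/r₊)^M and κ₀ = (r₀/n)ⁿ. Fix a direction X/|X| for which W ∈ B.

For each i, the condition δ_i(W) ∈ (r₋,r₊] confines log|X| to an interval of length at most log(r₊/r₋). The interval [log r₀, log r₋] has length M log(r₊/r₋)+1. So a subset of it of length at least 1 avoids all these conditions.

For log|X| in that subset, δ_ι(W) ≤ |X| ≤ r₋, and X belongs to the near part. The density of log|X| there is at least

$$\frac{r_0^n\,e^{-1/2}}{2^{n/2-1}\Gamma(n/2)}\ge\kappa_0 .$$

Integrating over directions proves the claim.

*Step 3: the far part is negligible.* On the far part, |X| > r₊ and 𝒮 ≥ −|X|². By (2), its contribution is at least −μ(B)·E[|X|²; |X|>r₊]. Moreover,

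$$E[|X|^2;|X|>r_+]\le 8e^{-r_+^2/8}\,Ee^{|X|^2/4}=8\cdot2^{n/2}e^{-r_+^2/8}.$$

Since log(1/κ₀) = O(M² log(Mr₊)), this is at most κ₀/4 when c₀ is large. Steps 1–3 give

$$E[\mathcal S;\ W\in A\cap B]\ge\kappa_0\mu(B)/4. \tag{3}$$

*Step 4: passing to a simplex.* We have {δ_i ≤ r} = rK_i, where K_i = L_i(C_i∩[−1,1]ⁿ). This polytope has at most (M+2n)ⁿ vertices, and hence exp(poly(M)) facets.

The set A is a bounded Boolean combination of the polytopes r_±K_i. Up to a null set, it is therefore a union of bounded cells of an arrangement of exp(poly(M)) hyperplanes in dimension D+1. Triangulate each cell using its own vertices. This partitions A, up to a null set, into exp(poly(M)) simplices. By (3), one of them satisfies the lemma. ∎

### 3.3 Finding the filter

The signal in Lemma 6 might come from ξ rather than z. This happens on pieces that V already explains, so we first delete those pieces. The deleted sets are cones, so Lemma 6 still applies afterwards.

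**Lemma 7.** For conical F, the procedure required by Proposition 4 exists with L, 1/λ and 1/τ at most exp(poly(M))·η^{−O(1)}. The same bound holds for its number of examples. It also holds for its running time and the cost of evaluating a filter, once examples are projected onto V.

*Proof.* Take κ ≤ 1 from Lemma 6 and set

$$p=\frac{\eta^2}{M},\quad \alpha=\Big(\frac{\kappa}{100M}\Big)^2,\quad T=\Big\lceil\frac{\log(2/p)}{\alpha}\Big\rceil,\quad \zeta=\frac{p^2}{2T},\quad \sigma=\frac{\kappa p\zeta}{32M},\quad \tau=\frac{\kappa p\sigma}{32M}.$$

For c ∈ V define the *wedge*

$$\Sigma(c)=\{(v,t):|t-\langle c,v\rangle|\le\zeta|\langle e_1,v\rangle|\}.$$

Wedges are cones and form a (D,2)-linear family. Intersections of D+2 halfspaces in V×ℝ form a ((D+2)², D+2)-linear family, which contains all simplices.

Start with B = V×ℝ, and write ν = μ(· | B). The procedure is:

1. Use Lemma 5 to list an α-cover of the wedges under ν. Estimate the ν-measure of each listed wedge to within α.
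2. If some estimate is at least 2α, delete that wedge from B and return to step 1.
3. Otherwise, list an α-cover under ν of the intersections of D+2 halfspaces. For each listed set Δ, output the filter 1{W∈Δ∩B}.

The outputs are τ-filters because of the Gaussian smoothing by τξ.

We sample ν by rejection. We abort after T deletions, or on exceeding a sample budget that suffices with high probability when μ(B) ≥ p/2. The stated costs follow, including repetitions that bring the total failure probability below 1/(1000M). Assume from now on that no random step fails and that err(V) > η².

*The procedure reaches step 3.* By (1), some piece j has p_j > p and σ_j > p. Given (v,ξ), the variable ⟨a_j,x⟩ is Gaussian with standard deviation σ_j. So every wedge satisfies

$$P(x\in C_j,\ W\in\Sigma(c))\le\zeta/p.$$

After at most T deletions, we therefore have μ(B) > p−Tζ/p = p/2. Each deletion multiplies μ(B) by at most 1−α, and (1−α)^T ≤ p/2. So there are fewer than T deletions. At step 3,

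$$\mu(B)\ge p/2,\qquad \nu(\Sigma(c))\le4\alpha\quad\text{for every }c\in V. \tag{4}$$

*A listed set inherits the signal.* By (2), E[𝒮² | W∈B] ≤ E(n+|X|²)² ≤ 9n². Let Δ be a listed set within α of the simplex from Lemma 6, and put Ω = Δ∩B. Cauchy–Schwarz gives

$$E[\mathcal S;\,W\in\Omega]\ge(\kappa-3n\sqrt\alpha)\,\mu(B). \tag{5}$$

Since m−|z|² = 𝒮−(1−ξ²), it remains to bound from above the quantities

$$J_i=E[1-\xi^2;\ x\in C_i,\ W\in\Omega].$$

*Pieces with σ_i ≤ σ.* The variable ⟨Πa_i,x⟩+τξ is a centred Gaussian, independent of v, with standard deviation at most 2σ. Its absolute value exceeds ζ|⟨e₁,v⟩| with probability at most 2σ/ζ. When it does not, x ∈ C_i implies W ∈ Σ(P_V a_i). By (4),

$$J_i\le P(x\in C_i,\ W\in B)\le4\alpha\mu(B)+2\sigma/\zeta .$$

*Pieces with σ_i > σ.* Put π(ξ) = P(x∈C_i, W∈Ω | ξ), e = Πa_i/σ_i and s = τξ/σ_i. Translating x by se fixes v and adds τξ to ⟨a_i,x⟩. Let f be the Gaussian density times the indicator of C_i. Then

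$$|\pi(\xi)-\pi(0)|\le\|f(\cdot-se)-f\|_{L^1}\le2\varphi(0)|s|\le\tau|\xi|/\sigma .$$

The middle inequality holds because f is unimodal on each line parallel to e. Since E(1−ξ²) = 0, we obtain

$$J_i=E[(1-\xi^2)(\pi(\xi)-\pi(0))]\le2\tau/\sigma.$$

Combining these bounds with (4) and (5), the signal of 1{W∈Ω} is at least

$$(\kappa-3n\sqrt\alpha-4M\alpha)\mu(B)-\frac{2M\sigma}{\zeta}-\frac{2M\tau}{\sigma}\ \ge\ \frac{3\kappa p}{8}-\frac{\kappa p}{16}-\frac{\kappa p}{16}=\frac{\kappa p}{4}.$$

So we may take λ = κp/4. ∎

### 3.4 Regression on the subspace

A grid on V would cost ε^{−Ω(D)}, so we use boosting by reweighting instead, in the manner of [Cl, Fr].

Let N = poly(M)·ε⁻⁵ be large enough, and put η = ε/(60√N). Proposition 4 and Lemma 7 give V with err(V) ≤ η².

Averaging over an independent copy of z shows that, for some z₀, the function G(v) = F(v+z₀) satisfies E(F(x)−G(v))² ≤ 2η². Draw N fresh examples. By Markov's inequality and a union bound, with probability at least 0.99 all of them satisfy |y−G(v)| ≤ ε/4.

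Consider functions h_θ specified by M polyhedra in V, each with M inequalities, and by M affine functions. At a point v, the function h_θ uses the affine function of the first polyhedron containing v, and it is 0 if there is none. The function G has this form. The error sets

$$R_\theta=\{(v,y):|h_\theta(v)-y|>\varepsilon/4\}$$

form a (q,r)-linear family with q, r = poly(M).

Give each example weight 1, and let T′ be the least odd integer at least 5 log N. Repeat the following T′ times:

- Apply Lemma 5, with α = 1/8, to the weighted examples. The error set of G has weight zero, so some listed R_θ has at most 1/8 of the total weight.
- Record that h_θ, and double the weights of the examples in R_θ.

The final total weight is at most N(9/8)^{T′} < 2^{T′/2}. So every example lies in fewer than half of the recorded error sets.

The points lying in at least half of these sets form a member of a (qT′,rT′)-linear family, and this member contains no example. By the ε-net theorem and the choice of N, its measure is at most ε⁴/(576M²), with probability at least 0.99. Outside it, the median of the recorded functions is within ε/4 of F.

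Let h be this median clipped to [−R,R], where R = 6M/ε, and let F̄ be F clipped in the same way. Since |F(x)| ≤ |P_U x|, we have EF⁴ ≤ 3M². Therefore

$$\|h-\bar F\|^2\le\frac{\varepsilon^2}{16}+4R^2\cdot\frac{\varepsilon^4}{576M^2}=\frac{5\varepsilon^2}{16},\qquad \|\bar F-F\|^2\le\frac{EF^4}{R^2}\le\frac{\varepsilon^2}{12}.$$

Hence ‖h−F‖ ≤ ε. With Lemma 5 amplified, the total failure probability is below 0.1, and all costs are as stated. This proves Theorem 1. ∎

## 4. Biases and noise: proof of Theorem 2

With biases we cannot rescale, and a different argument is needed. In this section C denotes constants depending only on M, which may change from line to line.

**Proposition 8.** Let m ≤ M, and let G : ℝ^m → ℝ be 1-Lipschitz of complexity at most M. Let z ∼ N(0,I_m) and 0 < η ≤ 1/2. If Var G(z) ≥ η², then some θ ∈ [0,1] satisfies

$$\big|E[e^{\mathrm i\theta G(z)}(m-|z|^2)]\big|\ge\eta^{C}.$$

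We first rule out exact cancellation among the pieces. The Nullstellensatz then makes this quantitative.

### 4.1 No exact cancellation

Let 𝒫 be the set of complex polynomials of degree at most 2 that vanish at 0. Let 𝒬 ⊂ 𝒫 consist of those of degree exactly 2. For words w over the alphabet 𝒬, define

$$I_\varnothing=1,\qquad I_{qw}(y)=\int_0^y e^{-q(t)}I_w(t)\,dt .$$

The next lemma is an instance of known independence results for iterated integrals [DDMS], combined with Liouville's argument for the Gaussian integral. We include a direct proof.

**Lemma 9.** The functions e^{−p}I_w, for p ∈ 𝒫 and words w, are linearly independent over ℂ(y).

*Proof.* Suppose Σ r_{p,w}e^{−p}I_w = 0 is a nontrivial relation. Choose it so that the greatest word length n is minimal, and then so that the number of terms of length n is minimal. After multiplying by an exponential and a rational function, we may assume r_{0,w₀} = 1 for some w₀ of length n.

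Differentiating gives a relation with coefficients

$$r'_{p,w}-p'r_{p,w}+\sum_{q\in\mathcal Q}r_{p-q,\,qw}.$$

It has fewer terms of length n and none longer. By minimality, all these coefficients vanish.

For |w| = n this says r′_{p,w} = p′r_{p,w}, which forces r_{p,w} = 0 unless p = 0. If n = 0, the original relation now reads 1 = 0.

Otherwise write w₀ = qw₁. The coefficient of e^{−q}I_{w₁} gives r′−q′r+1 = 0 for r = r_{q,w₁}. A pole of r would give r′ a pole of higher order, so r is a polynomial. Clearly r ≠ 0. Then q′r has larger degree than r′+1, a contradiction. ∎

Attach functions h_i, E_i, K_i to the nodes of a finite rooted forest, and consider the system

$$h_i''=0,\qquad E_i'=-h_ih_i'E_i,\qquad K_i'=\sum_{j\text{ child of }i}h_j'E_jK_j. \tag{6}$$

For any complex initial data, its solution consists of entire functions. Put

$$s=\sum_{i\text{ root}}h_iE_iK_i,\qquad \rho=\sum_{i\text{ root}}h_i'E_iK_i. \tag{7}$$

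**Lemma 10.** For every complex solution of (6), s ≡ 0 implies ρ ≡ 0.

*Proof.* Put q_i = (h_i²−h_i(0)²)/2, so that E_i = E_i(0)e^{−q_i}. If h_i′ ≠ 0, then q_i ∈ 𝒬. By induction from the leaves, each K_i is a linear combination of the I_w with constant coefficients.

A root with h_i′ = 0 contributes nothing to ρ, and contributes to s only terms with p = 0. For any other root, put c_i = E_i(0)/h_i′. Then

$$h_iE_i=c_i\,q_i'\,e^{-q_i},\qquad h_i'E_i=c_i\,q_i''\,e^{-q_i}.$$

So there are constants c_{q,w}, with q ∈ 𝒬, such that

$$s=\sum c_{q,w}\,q'e^{-q}I_w+(\text{terms with }p=0),\qquad \rho=\sum c_{q,w}\,q''e^{-q}I_w .$$

If s ≡ 0, Lemma 9 shows that every c_{q,w} is zero. ∎

### 4.2 Proof of Proposition 8

It suffices to treat η below a constant depending on M. Put δ = η⁵. We use the following elementary fact twice.

**(T)** Let N ≤ C. Suppose |f^{(N+1)}| ≤ δ^{−C} on [0,δ], and |f^{(j)}(0)| ≥ δ^C for some j ≤ N. Then max_{[0,δ]}|f| ≥ δ^{C′} for another constant C′.

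Indeed, Taylor's theorem and the equivalence of norms on polynomials of degree at most N give max_{[0,t]}|f| ≥ c_Nδ^C t^N − δ^{−C}t^{N+1} for t ≤ δ. Take t to be a large enough power of δ.

*Step 1: the density and the signal.* Subtract a constant so that G has median 0. For each piece with a_i ≠ 0, let h_i(y) = (y−b_i)/|a_i| and E_i = φ(h_i). Let K_i(y) be the (m−1)-dimensional Gaussian measure of

$$\{w\perp a_i:\ w+h_i(y)\,a_i/|a_i|\in C_i\}.$$

Define s and ρ by (7), with these pieces as the roots. The law of G is ρ(y)dy plus at most M atoms. On C_i we have ⟨z,∇G⟩ = G−b_i, so Stein's identity gives

$$E[G^{j+1}(|z|^2-m)]=(j+1)\,E[G^j\langle z,\nabla G\rangle]=(j+1)\int y^js(y)\,dy. \tag{8}$$

Gaussian concentration gives EG⁴ ≤ 3, so the Paley–Zygmund inequality gives P(|G|>η/2) ≥ 3η⁴/16. Replacing G by −G if necessary, assume P(G>η/2) ≥ 3η⁴/32.

Since G is 1-Lipschitz, Gaussian isoperimetry gives ρ(y) ≥ ½ min{P(G≤y), P(G>y)} almost everywhere. Thus

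$$\rho\ge\eta^4/30\quad\text{almost everywhere on }(0,\eta/2). \tag{9}$$

*Step 2: the differential system.* Each K_i is the Gaussian measure K(y) of a polyhedron with at most M fixed normals and with offsets affine in y. Cut the y-axis at a bounded number of points so that, on each resulting open interval:

- each constraint with zero normal is always true or always false;
- among constraints with the same unit normal, the same one is always tightest;
- each pair of opposite constraints always, or never, leaves a slab with nonempty interior.

On such an interval, either K ≡ 0, or the polyhedron is defined by constraints ⟨n_j,w⟩ ≤ h_j(y) with unit normals and distinct bounding hyperplanes. In the second case, differentiating in each offset gives

$$K'=\sum_j h_j'\,\varphi(h_j)\,K_j.$$

Here K_j is the Gaussian measure of the section by the j-th hyperplane, translated to n_j^⊥. It is a function of the same kind in one dimension fewer. In dimension zero the sum is empty.

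Iterating, we cut ℝ into at most C intervals. On each one, s and ρ come from a real solution of (6) on a forest with at most C nodes, with E_i = φ(h_i) and 0 ≤ K_i ≤ 1.

*Step 3: removing remote faces.* By (9), there is y₀ ∈ (0,η/2) with ρ(y₀) ≥ δ that is at distance more than 2δ from all interval endpoints and all zeros of nonconstant h_i. On J = [y₀−δ, y₀+δ], every node then satisfies |h_i′| ≤ |h_i|/δ.

Call a node *remote* if |h_i| ≥ 1/δ throughout J. For a remote node, both |h_i|E_i and |h_i′|E_i are at most ω = δ⁻²e^{−1/(2δ²)} on J. Every other node has |h_i′| ≤ δ⁻² and |h_i| ≤ 3/δ on J.

Delete the remote nodes and their descendants. Solve (6) on the remaining forest with the same data at y₀, and mark the new functions with tildes. Since h_i is affine, ∫_J|h_i′|E_i ≤ 1. Induction from the leaves therefore gives |K_i−K̃_i| ≤ Cω on J. For small δ it follows that

$$|s-\tilde s|\le e^{-1/\delta}\ \text{ on }J,\qquad \tilde\rho(y_0)\ge\delta/2. \tag{10}$$

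*Step 4: the Nullstellensatz.* Let π(y) list the values h_i, h_i′, E_i, K̃_i at y over the remaining nodes. On J its entries are at most δ⁻² in absolute value. By (6), there are polynomials S_j and P, depending only on the forest, such that

$$\tilde s^{(j)}(y)=S_j(\pi(y)),\qquad \tilde\rho(y)=P(\pi(y)).$$

We consider the ideal generated by the S_j, as in Bautin's method [Ba]. Every complex vector π is the initial datum of an entire solution of (6). So Lemma 10 says that P vanishes on the common complex zero set of all the S_j. Hilbert's basis theorem and Nullstellensatz give a polynomial identity

$$P^{\,r}=\sum_{j=0}^{N}A_jS_j .$$

There are finitely many forests with at most C nodes. Hence r, N and the degrees and coefficients of the A_j are bounded in terms of M.

Evaluating at π(y₀) and using (10) gives |s̃^{(j)}(y₀)| ≥ δ^C for some j ≤ N. All derivatives of s̃ up to order N+1 are at most δ^{−C} on J. By (T), the bound on s̃′, and (10),

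$$|s|\ge\delta^C\ \text{ on an interval }J'\subset J\text{ of length at least }\delta^C. \tag{11}$$

*Step 5: passing to moments.* Order the functions with the E_i first, followed by the K_i from the leaves upward. Then (6) is a Pfaffian chain of bounded length and degree: each derivative is a polynomial in y and the functions up to that position.

Khovanskii's theorem [Kh] says that a polynomial in y and such a chain either vanishes identically or has a number of real zeros bounded in terms of the length and the degrees. So s changes sign at most C times on ℝ, say at y₁,…,y_L.

For a suitable sign, the polynomial

$$\chi(y)=\pm\prod_{l=1}^L\frac{y-y_l}{1+|y_l|}$$

satisfies χs ≥ 0 almost everywhere. Its coefficients have absolute sum at most 1. At least half of J′ ⊂ [−1,1] lies at distance at least |J′|/(4L+1) from every y_l, and there |χ| ≥ δ^C. So (11) gives ∫χs ≥ δ^C. By (8), some j ≤ L satisfies

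$$|E[G^{j+1}(m-|z|^2)]|\ge\delta^C .$$

Thus Ψ(θ) = E[e^{iθG}(m−|z|²)] has |Ψ^{(j+1)}(0)| ≥ δ^C. Its derivatives of bounded order are at most C, because G is sub-Gaussian. A second application of (T) proves the proposition. ∎

### 4.3 The algorithm

Put η = ε/2. Given V, let R = (2 log(4D/η²))^{1/2}, and let ℓ = η^{C₁} for a large constant C₁ = C₁(M). Cover [−R,R]^D ⊂ V by a grid of cubes Q of side ℓ. For every cube Q and every multiple θ ∈ [0,1] of ℓ, output

$$1\{v\in Q\}\cos(\theta y)\qquad\text{and}\qquad 1\{v\in Q\}\sin(\theta y).$$

These are 1-filters, and there are at most η^{−C} of them.

Suppose err(V) > η². For almost every v, the function G_v(z) = F(v+z) has complexity at most M and variance at most 1. Therefore

$$P(\operatorname{Var}G_v\ge\eta^2/4)>3\eta^2/4>P(|v|_\infty>R).$$

Put Ψ(v,θ) = E_z[e^{iθG_v(z)}(m−|z|²)]. Proposition 8 gives v₀ ∈ [−R,R]^D and θ₀ ∈ [0,1] with |Ψ(v₀,θ₀)| ≥ η^C.

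Since |F(0)| ≤ 1, the function Ψ is CR-Lipschitz on the region covered by the grid. For large C₁, some grid value θ and cube Q therefore satisfy

$$|\Psi(v,\theta)-\Psi(v_0,\theta_0)|\le\tfrac12|\Psi(v_0,\theta_0)|\quad\text{for all }v\in Q.$$

Also P(v∈Q) ≥ η^C, and |Ee^{iθξ}| ≥ 1−θ²/2 ≥ 1/2. By independence of the noise,

$$\big|E[1\{v\in Q\}e^{\mathrm i\theta y}(m-|z|^2)]\big|=|Ee^{\mathrm i\theta\xi}|\cdot\big|E[\Psi(v,\theta);\,v\in Q]\big|\ge\eta^C .$$

So one of the filters has signal at least η^C in absolute value. Proposition 4 yields V with dim V ≤ 6M and err(V) ≤ ε²/4.

It remains to estimate f(v) = E[y | v]. This function is 1-Lipschitz, with |f(0)| ≤ 1+√M and Var(y | v) ≤ 2. Partition [−C/ε,C/ε]^D into cubes of side ε/C. Output the average label in each cube, and output 0 in empty cubes and outside the box.

With N examples, the standard bound for this estimator [GKKW, Theorem 4.3] gives expected squared error on the box at most D(ε/C)² + ε^{−C′}/N. The Gaussian tail controls the error outside the box. For large C and N = ε^{−O_M(1)}, the total is at most ε²/400. By Markov's inequality, ‖h−f‖ ≤ ε/2 with probability at least 0.99, and then ‖h−F‖ ≤ ε. This proves Theorem 2. ∎

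## 5. The lower bound: proof of Theorem 3

We use the hidden-direction moment-matching method of [DKS]. Constants in this section depend only on N. Put k = 4N.

*Choosing the centres.* We first find finitely many distinct points z_j such that

$$\sum_j\varphi^{(r)}(z_j)=0\qquad(1\le r\le2k). \tag{12}$$

Let Γ = (φ′,…,φ^{(2k)}). Since ∫Γ = 0, Poisson summation shows that Σ_{j∈ℤ}Γ(jh) tends to zero faster than any power of h. So for small h, a long enough finite part of this sum has norm at most h².

The components of Γ′ are linearly independent functions. Hence there are 2k points at which the values of Γ′ form a basis. By the inverse function theorem, moving the grid points nearest to these by O(h²) cancels the finite sum exactly. For small h the points remain distinct, which proves (12).

*The networks.* Put t = √ε and

$$g(z)=\sum_j(t-|z-z_j|)_+ .$$

For small t the summands have disjoint supports. Each uses three ReLUs. So for every unit vector u, the function F_u(x) = g(⟨u,x⟩) is a 1-Lipschitz one-hidden-layer network whose size S depends only on N.

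Let H_l be the orthonormal Hermite polynomials. Put ζ_l(y) = E[H_l(z) | g(z)=y] and λ_l² = Eζ_l² ≤ 1. For 0 < s < t and 1 ≤ l ≤ k, Taylor's theorem and (12) give

$$\zeta_l(t-s)=\frac{(-1)^l}{\sqrt{l!}}\cdot\frac{\sum_{j,\pm}\varphi^{(l)}(z_j\pm s)}{\sum_{j,\pm}\varphi(z_j\pm s)}=O(t^k).$$

Since Eζ_l = 0 and P(g=0) ≥ 1/2, also ζ_l(0) = O(t^k). Thus λ_l = O(t^k) for 1 ≤ l ≤ k.

*One query reveals little.* Let P_u be the law of (x,F_u(x)), and let P₀ be the product of its marginals, which does not depend on u. For independent uniform unit vectors u and u′, put

$$b^2=\sum_{l\ge1}\lambda_l^2\,E|\langle u,u'\rangle|^l\le O(t^{2k})+E\frac{|\langle u,u'\rangle|^{k+1}}{1-|\langle u,u'\rangle|}=O(t^{2k}+d^{-k/2}).$$

The last step holds for d ≥ 7 by Cauchy–Schwarz. So b = O(min(d,1/ε)^{−N}). We claim that every query q satisfies

$$E_u|P_uq-P_0q|\le b. \tag{13}$$

For 0 < r < 1, let P_u^r be obtained from P_u by replacing x with rx+√(1−r²)x′, where x′ is an independent standard Gaussian. By Mehler's formula, its density with respect to P₀ is

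$$1+\sum_{l\ge1}r^l\zeta_l(y)H_l(\langle u,x\rangle).$$

Let f(u) be the sign of P_uq−P₀q. By Hermite orthogonality, the density of the signed measure E_u[f(u)(P_u^r−P₀)] has L²(P₀)-norm at most b. So this measure has total variation norm at most b. Total variation is lower semicontinuous under weak convergence, so letting r → 1 proves (13).

*Conclusion.* Fix the algorithm's random bits, and answer every query q by P₀q. The queries and the output h then do not depend on u. By (13) and Markov's inequality, all answers are valid for P_u except on a set of u of measure at most Qb/τ.

We have ‖F_u‖² = Ω(t³). If |⟨u,u′⟩| ≤ 1/2, the two projections have bounded joint density, so E[F_uF_{u′}] = O(t⁴). For small t this gives ‖F_u−F_{u′}‖² > 4t⁴ = 4ε².

Hence the directions u for which h is ε-accurate all lie in one set of the form {u : |⟨u,u₀⟩| > 1/2}, which has measure at most 4/d. Therefore 2/3 ≤ Qb/τ + 4/d, and Theorem 3 follows. ∎
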